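\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\def\R{\mathbb R}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\inn{{\rm in}}
\def\out{{\rm out}}
\title{Self-similar closing of dry spots and stalling of contact lines
for the thin-film equation with Navier slip}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The thin-film equation with quadratic mobility and zero contact angle is studied
on the line and in the plane. It is proved that it has exact self-similar
solutions of the second kind in which a dry spot closes in finite time. These are
capillary counterparts of the Aronson--Graveleau solution of the porous medium
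equation. In contrast with that equation, the closing law is not unique: the
radius can vanish like $(T-t)^{\sigma_k}$ for infinitely many exponents, whose
asymptotic behaviour is determined. On the line, the same construction shows that
a single advancing contact line can come to rest in finite time. The exponents
are selected by an exponentially small splitting, which is estimated from above
and from below.

\medskip
\noindent\textbf{AMS (MOS) subject classification:}
35K65, 35R35, 35C06, 34E15, 34M40, 76A20.
\end{abstract}

\section{Introduction}
The object of this paper is the thin-film equation
\begin{equation}\label{tfe}
\partial_th+\operatorname{div}(h^2\nabla\Delta h)=0\qquad\text{in }\{h>0\},
\end{equation}
where $x\in\R^d$ with $d=1$ or $2$. On the contact line $\partial\{h>0\}$, which
has unit normal $n$ and normal velocity $V_n$, we prescribe
\begin{equation}\label{fb}
h=|\nabla h|=0,\qquad V_n=\lim h\nabla\Delta h\cdot n .
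\end{equation}
The unknown $h\ge0$ is the height of a viscous film driven by surface tension.
The mobility $h^2$ describes Navier slip at heights below the slip length, and
\eqref{fb} describes complete wetting.

Our aim is to understand how a dry spot can close. For the porous medium
equation this is the classical focusing problem. Aronson and Graveleau \cite{AG}
found a radial self-similar solution with a shrinking hole. Its exponent is not
given by dimensional analysis, but it is unique, and Angenent and Aronson
\cite{AA} showed that this solution governs radial focusing. It is also classical
that a one-dimensional porous medium interface keeps a positive speed once it has
started to move \cite{CF}. These results depend on phase plane analysis or on the
comparison principle, and neither is available for \eqref{tfe}. Three questions
therefore arise. Does \eqref{tfe}--\eqref{fb} have a self-similar focusing
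solution in the plane? Is its exponent unique? Can an advancing contact line stop?

Let us recall what is known. Nonnegative weak solutions were constructed in
\cite{BF,BBD,BP,Gr}. Self-similar spreading droplets, whose exponent is fixed by
conservation of mass, were obtained in \cite{BPW,FB}, and self-similar lifting
from a touchdown point in \cite{CKV}. Problem \eqref{tfe}--\eqref{fb} is well
posed near the travelling wave \cite{GGKO,GP}, and in that regime the speed of
the contact line stays positive. The recent papers \cite{HJ1,HJ2} prove rupture
or positivity of initially positive films for other mobilities. The closest work
to ours is \cite{Zh}, where the healing of capillary films is described by
self-similar solutions of the second kind on the basis of experiments, numerics
and formal analysis. We know of no existence proof for such a solution of
\eqref{tfe}--\eqref{fb} in the plane. On the line, the only example known to us
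is the collision of two travelling waves.

We answer the three questions: focusing solutions exist, their exponents form an
unbounded set, and a contact line can stop, with its speed vanishing to
arbitrarily high order. Our solutions are exactly self-similar and have large
exponents. We do not treat the smallest exponent, nor stability, nor the
realization of these rates by films of finite mass.

The proof rests on the fact that, for large exponents, the profile equation is a
slow passage through a Hopf bifurcation along the family of stationary
paraboloids. Such passages are governed by singularities in complex slow time, as
in Neishtadt's theory of delayed loss of stability \cite{Ne}; the role of a
complex fold is studied in \cite{Ne2}. Selection of thin-film profiles by
exponentially small terms was found formally for van der Waals rupture in
\cite{CTW}. We also borrow the description of the contact line by an unstable
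manifold from \cite{GGO}, and a sign argument for cyclic feedback systems from
\cite{MS}. All the estimates that we need are proved below.

Section~\ref{sec:main} contains the setting and the statements.
Section~\ref{sec:proof} contains the proofs: we study the orbits leaving the
contact line, construct two slow solutions in the complex plane, estimate their
splitting, and then match. Two lemmas on explicit functions are collected in the
Appendix.

\section{Setting and main results}\label{sec:main}
Throughout the paper $d\in\{1,2\}$, $D:=2d(d+2)$, and $T\in\R$ is the closing
time.

\subsection{Self-similar setting}
For $\sigma>1$ we put
\[
\delta:=\frac1{2\sigma},\qquad\gamma:=2-\delta,\qquad R(t):=(T-t)^\sigma,
\]
and we look for solutions of the form
\begin{equation}\label{ans}
h(x,t)=\sigma^{1/2}R(t)^\gamma H\bigl(|x|/R(t)\bigr),\qquad H=0\text{ on }[0,1].
\end{equation}
Write $y$ for the argument of $H$ and $\Delta H=H_{yy}+(d-1)H_y/y$. Then
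\eqref{tfe} becomes
\begin{equation}\label{prof4}
y^{1-d}\bigl(y^{d-1}H^2(\Delta H)_y\bigr)_y=\gamma H-yH_y .
\end{equation}
If the flux vanishes at $y=1$, one integration gives
\begin{equation}\label{prof}
H^2(\Delta H)_y=(d+\gamma)\,y^{1-d}\int_1^yu^{d-1}H(u)\,du-yH .
\end{equation}

\subsection{Concept of solution}
\begin{defin}\label{def}
A closing profile with exponent $\sigma$ is a positive solution
$H\in C^\infty(1,\infty)$ of \eqref{prof} such that
\begin{equation}\label{front}
H\sim\sqrt{8/3}\,(y-1)^{3/2},\qquad H_y\sim\sqrt6\,(y-1)^{1/2}
\qquad\text{as }y\searrow1,
\end{equation}
and such that, for some $H_\infty>0$ and every $j\ge0$,
\begin{equation}\label{far}
y^{-\gamma}H\to H_\infty,\qquad\partial_y^jH=O(y^{\gamma-j})
\qquad\text{as }y\to\infty .
\end{equation}
\end{defin}

\begin{remark}\rm
Condition \eqref{front} is the local behaviour of the travelling wave. Condition
\eqref{far} says that the film has a finite, positive limit at time $T$ away from
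the origin. It is this condition that selects the exponent.
\end{remark}

\subsection{Main results}
The constants $\Theta_1\approx6.1$ and $\Theta_2\approx9.2$ are defined in
Lemma~\ref{lem:phase}.

\begin{thm}\label{thm:prof}
For every sufficiently large integer $k$ there is a closing profile with exponent
$\sigma_k$, and
\[
\sigma_k=\frac{2\pi k}{\Theta_d}+o(k)\qquad\text{as }k\to\infty .
\]
\end{thm}

We write $\gamma_k:=2-1/(2\sigma_k)$.

\begin{thm}\label{thm:plane}
Let $d=2$. For every sufficiently large $k$, problem \eqref{tfe}--\eqref{fb} has
a radial self-similar solution on $(-\infty,T)$ whose dry set is the disc
$|x|\le(T-t)^{\sigma_k}$. The functions $\nabla h$ and $h\nabla\Delta h$ are
bounded on bounded sets, and \eqref{tfe} holds in the sense of distributions
across the contact line. Moreover, $h(\cdot,t)$ converges smoothly on compact
subsets of $\R^2\setminus\{0\}$, as $t\nearrow T$, to a positive multiple of
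$|x|^{\gamma_k}$.
\end{thm}

\begin{thm}\label{thm:line}
Let $d=1$. For every sufficiently large $k$, problem \eqref{tfe}--\eqref{fb} has
a solution on $(-\infty,T)$ whose wet set is the half-line
$x>R(t)=(T-t)^{\sigma_k}$. For $t<T$ the contact line advances and is
nondegenerate:
\[
h(x,t)\sim\bigl(8|\dot R(t)|/3\bigr)^{1/2}(x-R(t))^{3/2}
\qquad\text{as }x\searrow R(t).
\]
Its speed tends to zero as $t\nearrow T$, and $h(\cdot,T)$ is a positive multiple
of $x_+^{\gamma_k}$.
\end{thm}

\section{Proofs}\label{sec:proof}
Constants denoted by $C$ are independent of $\sigma$.

\subsection{Reduction to a slow--fast system}
Let $\xi=\log y$, let a prime denote $d/d\xi$, and set
\[
A=\frac H{y^2},\qquad b=\frac{H_y}{2y},\qquad c=\frac{\Delta H}{2d},\qquad
m=\frac{d+\gamma}{y^{d+2}}\int_1^yu^{d-1}H\,du .
\]
Equation \eqref{prof} turns into
\begin{equation}\label{sys}
A'=2(b-A),\quad b'=d(c-b),\quad c'=\frac{m-A}{2dA^2},\quad
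m'=(d+2)(A-m)-\delta A .
\end{equation}
Put $p=b-A$, $q=c-b$, $r=A-m$, $w=(p,q,r)/A$ and $W=DA^2$. Then
\begin{equation}\label{wsys}
W'=4Ww_1,\quad w'=\mathsf Mw-2w_1w+\delta e_3,\quad
\mathsf M=\begin{pmatrix}-2&d&0\\0&-d&-\frac{d+2}W\\2&0&-d-2\end{pmatrix}.
\end{equation}
The eigenvalues of $\mathsf M$ solve
\begin{equation}\label{char}
(\lambda+2)(\lambda+d)(\lambda+d+2)=-D/W .
\end{equation}
They are labelled $\lambda_+,\lambda_-,\lambda_3$ in the Appendix. For $0<W<15$
we have $\lambda_-=\overline{\lambda_+}$, $\Im\lambda_+>0$ and
$\lambda_3<-d-2<\Re\lambda_+$. By the Routh--Hurwitz criterion, all eigenvalues
have negative real part when $W>1/9$. We denote by $\mathsf E(W)$ the matrix
whose columns are the eigenvectors
\[
\Bigl(1,\ \frac{\lambda_j+2}d,\ \frac2{\lambda_j+d+2}\Bigr),\qquad j=+,-,3 .
\]

For $\delta=0$, system \eqref{sys} has the line of equilibria $A=b=c=m$, and it
has two further properties. First,
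\begin{equation}\label{lyap}
\Lambda:=c-\frac1{Dm}\qquad\text{satisfies}\qquad
\Lambda'=\frac{r^2(A+m)}{2dA^2m^2}\ge0 .
\end{equation}
Second, $(p,q,r)'=\mathsf M(p,q,r)$, and in reversed time this system is
cooperative in the variables $(-p,q,r)$. Hence an orbit that starts outside
\[
\mathcal C:=\pm\{p\le0,\ q\ge0,\ r\ge0\}
\]
never enters $\mathcal C$. On such an orbit $pq>0$ at each zero of $r$, so these
zeros are simple.

Suppose that such an orbit converges to an equilibrium with $W<15$, and write
$w=\mathsf E\,(\zeta,\bar\zeta,\chi)$. The third eigenvector lies in the interior
of $\mathcal C$, so $\zeta\ne0$ and $\chi/|\zeta|$ is bounded for large $\xi$.
Since $\lambda_3<\Re\lambda_+$ and $\Im\lambda_+>0$, it follows that
\begin{equation}\label{spiral}
\chi/|\zeta|\to0,\qquad\arg\zeta\to\infty .
\end{equation}
In particular, $r$ changes sign infinitely often.

\subsection{Orbits leaving the contact line}
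Let $\tau=y-1$ and write
\[
H=\tau^{3/2}u_0,\quad H_y=\tau^{1/2}u_1,\quad\Delta H=\tau^{-1/2}u_2,\quad
y^{1-d}\int_1^yu^{d-1}H\,du=\tau^{5/2}u_3 .
\]
In this subsection a dot stands for $\tau\partial_\tau$. We obtain
$\dot\tau=\tau$ and
\begin{align*}
\dot u_0&=u_1-\tfrac32u_0,&
\dot u_1&=u_2-\tfrac12u_1-(d-1)\tau u_1/y,\\
\dot u_2&=\tfrac12u_2-y/u_0+(d+\gamma)\tau u_3/u_0^2,&
\dot u_3&=u_0-\tfrac52u_3-(d-1)\tau u_3/y .
\end{align*}
The point $\tau=0$, $u=\sqrt{8/3}\,(1,\frac32,\frac34,\frac25)$ is an
equilibrium, with eigenvalues $1$, $-1$, $-\frac52$ and
$\frac14(-1\pm\sqrt{13})$. Its local unstable manifold is two-dimensional and
depends smoothly on $\delta$. In this manifold we take a small half-circle around
the equilibrium, parametrized by $\kappa\in[-1,1]$, with $\tau>0$ for
$|\kappa|<1$ and $\tau=0$ for $\kappa=\pm1$. Each $\kappa\in(-1,1)$ gives a local
solution of \eqref{prof} and \eqref{front}, which we call a \emph{front orbit}.
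Near $y=1$ we have $p,q,r>0$, so front orbits start outside $\mathcal C$.

We shall use the constants
\[
(U,l,\varrho):=\bigl(\tfrac58,\tfrac{13}{40},\tfrac23\bigr)\ \text{ if }d=1,
\qquad
(U,l,\varrho):=\bigl(0.4125,\,0.20375,\,\tfrac12\bigr)\ \text{ if }d=2 .
\]
They satisfy
\begin{equation}\label{const}
DlU>Dl\bigl(\varrho U+(1-\varrho)l\bigr)>1 .
\end{equation}

\begin{prop}\label{prop:front}
Let $\delta=0$. For a suitable orientation of the half-circle, there is
$\kappa_0\in(-1,1)$ such that every front orbit with $\kappa\in[\kappa_0,1)$
converges to an equilibrium with $W=W_\infty(\kappa)>1$. The function $W_\infty$
is continuous, $W_\infty(\kappa_0)\le DU^2$, and $W_\infty(\kappa)\to\infty$ as
$\kappa\to1$.
\end{prop}

\begin{proof}
\textbf{First step: the ends of the family.}
On $\tau=0$ the system for $(u_0,u_1,u_2)$ is cooperative. It has exactly one
equilibrium with $u_0>0$, and its unstable eigenvector is positive. Thus all
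three components increase along one unstable branch, which we label $\kappa=1$,
and decrease along the other.

On the increasing branch all three tend to infinity. For $\kappa$ close to $1$,
the front orbit therefore reaches a point with $\tau=\tau_0$ as small as we wish,
$u_1>0$, and $u_0,u_2$ as large as we wish. Let $H_0$ and $P_0$ be the values of
$H$ and $\Delta H$ there. As long as $y\le2$ and $\Delta H\ge P_0/2$, we have
\[
H\ge H_0+\tfrac18P_0(\tau-\tau_0)^2,\qquad(\Delta H)_y\ge-2/H .
\]
So $\Delta H$ decreases by at most
$C(H_0P_0)^{-1/2}=CP_0(u_0u_2^3)^{-1/2}<P_0/2$, and $\Delta H\ge P_0/2$ up to
$y=2$. Consequently $\Lambda|_{y=2}\to\infty$ as $\kappa\to1$. Since
$c>\Lambda$, also $\inf c\to\infty$.

On the decreasing branch $\dot u_2$ is negative and decreasing. Hence $u_2$, and
then $u_1$, become negative while $u_0$ is still positive. For $\kappa$ close to
$-1$, the front orbit thus reaches a point where $b,c<0$, and $A$ has been
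arbitrarily small up to that point. Afterwards $b$ and $c$ stay negative, and $A$
decreases, as long as $r>0$. So $m$ is arbitrarily small up to the first zero of
$r$.

\medskip\noindent\textbf{Second step: an inequality at the maxima of $m$.}
Consider a bounded maximal interval on which $r>0$. By a translation in $\xi$ we
may take it to be $y_0<y<1$. At $y=1$ we have $A=m=:a$, $P:=-p>0$ and
$Q:=-q>0$. On the interval $y^dq$ decreases, and $(y^2p)_y=d\,yq$. Therefore
\[
y^2p\le-P+d\,Q\int_y^1u^{1-d}\,du .
\]
Since $(y^{d+2}r)_y=2y^{d+1}p$, the left-hand side has mean zero on $(y_0,1)$ for
the weight $y^{d-1}$. The mean of the last integral is at most its mean on
$(0,1)$, which is $\frac12$. We obtain
\begin{equation}\label{PQ}
P\le\tfrac d2\,Q .
\end{equation}

\medskip\noindent\textbf{Third step: the first maximum.}
Let $y_0$ now be the contact line, and suppose that $a\ge U$. We claim that
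$c\ge l$ at $y=1$. Put $e:=a-c=P+Q$; it suffices to show that $e\le U-l$.

Let $d=1$, and set
\[
M=\int_{y_0}^yH,\qquad V=y-\frac{3M}H,\qquad K=2HH_{yy}-H_y^2 .
\]
Then $K_y=-2V$, $K(y_0)=0$ and $V(1)=0$, so that at $y=1$
\begin{equation}\label{K}
b^2-ac=\tfrac12\int_{y_0}^1V\,dy .
\end{equation}
As $H_y$ is concave, $(y-y_0)H_y\le2H$. This gives $3M\ge(y-y_0)H$, that is,
$V\le y_0$. Hence $b^2-ac\le\frac18$, and $e\le a+1/(8a)<3a$. By \eqref{PQ},
$b\ge a-e/3>0$, and so
\[
b^2-ac\ge ae/3 .
\]
It follows that $e\le3/(8a)<a$. Thus $c>0$ at $y=1$, and $H$ is convex on the
whole interval. Now $(2MH_y-H^2)_y=2MH_{yy}>0$ yields
$V_y=-2+3MH_y/H^2\ge-\frac12$. Therefore $V\le\min\{y_0,(1-y)/2\}$. The integral
of this minimum is $y_0(1-2y_0)$ if $y_0\le\frac13$ and $(1-y_0)^2/4$ otherwise,
hence at most $\frac18$. Using \eqref{K} again, we get
$e\le3/(16a)\le\frac3{10}=U-l$.

Let $d=2$, and use the variable $\ell=y^2\in(\ell_0,1)$. Set $K=2Aq-p^2$ and
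$v=r/A$. Then $K$ vanishes at $\ell_0$, and \eqref{sys} gives
$(\ell K)_\ell=p^2-v/4$. Since $p=\ell A_\ell$, the Cauchy--Schwarz inequality
yields $\int p^2\,d\ell\ge a^2\ell_0$.

To estimate $v$, note that $\ell^2H_{\ell\ell}=y^2q$ decreases. So $H_\ell$ is
concave as long as it increases, and it decreases afterwards. On the first part
$2H-(\ell-\ell_0)H_\ell\ge0$ by concavity. On the second part this expression
increases while $H_\ell\ge0$, and it is positive when $H_\ell<0$. Integration
gives $3\int_{\ell_0}^\ell H\ge(\ell-\ell_0)H$, whence
\[
v=1-\frac2{\ell H}\int_{\ell_0}^\ell H\le\frac13+\frac{2\ell_0}{3\ell}.
\]
Evaluating $K$ at $\ell=1$ and maximizing over $\ell_0$, we find
\[
16(2aQ+P^2)\le\tfrac43(1-\ell_0)-\tfrac83\ell_0\log\ell_0-16a^2\ell_0
\le\tfrac43+\tfrac83\exp\bigl(-\tfrac32-6a^2\bigr)<1.55 .
\]
In particular $P\le Q<a$, and then $2aQ+P^2\ge ae+e^2/4$. Since
$16(Ue+e^2/4)>1.552$ for $e\ge0.20875=U-l$, the claim follows.

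\medskip\noindent\textbf{Fourth step: convergence.}
Suppose first that $r$ never vanishes. Then $m$ increases and $c>\Lambda$
decreases, so the orbit converges to an equilibrium. By \eqref{spiral}, this
equilibrium has $W\ge15>DU^2$.

Suppose next that $m\ge U$ at the first zero of $r$. There $A=m>b>c\ge l$, and
$\Lambda>0$ by \eqref{const}. By \eqref{lyap} and \eqref{sys}, all four variables
remain above a positive constant, and the orbit is global. If $\Lambda$ were
unbounded, we would have $W\ge4$ for large $\xi$. Then $2|p|+3|q|+|r|$ would
decay exponentially and the orbit would converge, a contradiction. So $\Lambda$
and the orbit are bounded. By LaSalle's principle the orbit converges to the
unique equilibrium with the limiting value of $\Lambda$. This value is positive,
which means that $W_\infty>1$.

Consider the set of $\kappa$ for which $m$ exceeds $U$ before $r$ vanishes. It is
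open. By the first step it contains a neighbourhood of $1$, because $m>c$ at the
first zero of $r$, and it misses a neighbourhood of $-1$. Let $(\kappa_0,1)$ be
its last component. For $\kappa=\kappa_0$ the function $r$ has a first zero; this
zero is simple, so $m=U$ there. All orbits with $\kappa\ge\kappa_0$ therefore
converge. The line of equilibria is normally attracting for $W>1$. Hence the
convergence is locally uniform in $\kappa$, and $W_\infty$ is continuous. The
first step and \eqref{lyap} show that $W_\infty\to\infty$ as $\kappa\to1$.

\medskip\noindent\textbf{Fifth step: the orbit with $\kappa=\kappa_0$.}
We show that $c<U$ after the first zero of $r$. As long as this holds we have
$b,A,m\le U$, and then $c\ge l$ by \eqref{lyap}. The function $c$ increases only
where $r<0$. Consider a maximal interval of this kind, let $c_1\in[l,U)$ be the
initial value of $c$, and let a tilde denote subtraction of $c_1$. On the
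interval $\tilde c,\tilde b,\tilde A,\tilde m\ge0$. For $d=1$,
\[
(2\tilde b-\tilde A)'=2\tilde c-2(2\tilde b-\tilde A),\qquad
(3\tilde A-2\tilde m)'=3(2\tilde b-\tilde A)-3(3\tilde A-2\tilde m),
\]
and $2\tilde b-\tilde A\ge0$ initially by \eqref{PQ}. For $d=2$,
$(2\tilde A-\tilde m)'=4\tilde b-4(2\tilde A-\tilde m)$. In both cases
$\tilde A\ge\varrho\tilde m$. As $c'=-m'/(DA^2)$, inequality \eqref{const} gives
\[
c-c_1\le\frac1D\int_{c_1}^U\frac{dm}{(c_1+\varrho(m-c_1))^2}
=\frac{U-c_1}{Dc_1(\varrho U+(1-\varrho)c_1)}<U-c_1 .
\]
So $c$ never reaches $U$, and $W_\infty(\kappa_0)\le DU^2$.
\end{proof}

\subsection{Uniform estimates in the complex plane}
Let now $\delta>0$, and put
\[
s=1+W+\log W,\quad\omega=1+W,\quad
\hat w=\Bigl(1,\frac2d,-\frac{2W}{d+2}\Bigr),\quad
w=-\frac\delta{2\omega}(\hat w+z).
\]
Since $\mathsf M\hat w=2\omega e_3$ and $W_s=W/\omega$, system \eqref{wsys} gives
\begin{equation}\label{zsys}
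s'=-\frac{1+z_1}\sigma,\qquad
z_s=-\frac{\sigma\,\mathsf Mz}{1+z_1}
+\Bigl(\frac W{\omega^2}-\frac1{2\omega}\Bigr)(\hat w+z)-\hat w_s .
\end{equation}
The map $W\mapsto s$ sends the upper half-plane conformally onto the upper
half-plane slit along $i\pi+(-\infty,0]$. We extend its inverse by reflection
across the real axis. The point $W=-1$ is a fold, and near it
\begin{equation}\label{fold}
s-i\pi=-\frac{\omega^2}2+O(\omega^3),\qquad\lambda_+=\frac\omega N+O(\omega^2),
\qquad N:=\frac12+\frac1d+\frac1{d+2}.
\end{equation}

Let $s_c=\pi/\sqrt3$, let $\Sigma$ be the segment from $s_c$ to $i\pi$, and set
\[
\mathcal D^\out:=\{s:\ |\Im s|\le\pi,\ \sqrt3\,\Re s+|\Im s|\le\pi\}.
\]
On its horizontal sides $W\in[-1,0)$. With $\epsilon=1/100$, let $s_2$ be the
intersection of the rays $10+e^{5\pi i/6}\R_+$ and $i\pi+e^{i\epsilon}\R_+$. Let
$\mathcal D^\inn$ be the closed convex quadrilateral with vertices
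$s_c,10,s_2,i\pi$. On both domains the eigenvalues are distinct. In the lower
half of $\mathcal D^\out$ they are given by
$\lambda_\pm(\bar s)=\overline{\lambda_\mp(s)}$ and
$\lambda_3(\bar s)=\overline{\lambda_3(s)}$.

Writing $z=\mathsf E\eta$, so that $z_1=\eta_++\eta_-+\eta_3$, we arrive at
\begin{equation}\label{eta}
\partial_s\eta_j=-\frac{\sigma\lambda_j\eta_j}{1+z_1}+\frac{f_j(s,\eta)}{\omega^2},
\qquad j=+,-,3 .
\end{equation}
The $f_j$ are affine in $\eta$, with bounded holomorphic coefficients. To see the
boundedness as $W\to0$, note that
$\mathsf E=\operatorname{diag}(1,W^{-1/3},W^{1/3})\tilde{\mathsf E}$, where
$\tilde{\mathsf E}$ is holomorphic in $W^{1/3}$ and invertible at $0$. At $W=-1$
the vector $\hat w$ is the first column of $\mathsf E$. Hence, for bounded
$\eta$,
\begin{equation}\label{fplus}
f_+=-(1+\eta_+)+O(|\omega|)\qquad\text{as }s\to i\pi .
\end{equation}

\begin{prop}\label{prop:slow}
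Fix $C_0>0$. There is $K>0$ such that, for large $\sigma$, equation \eqref{eta}
has the following holomorphic solutions on the part of the indicated domain where
$|\omega|\ge K\sigma^{-1/3}$:
\begin{itemize}
\item a solution $\eta^\inn$ on $\mathcal D^\inn$, with $\eta^\inn(10)=0$;
\item for each real $\chi$ with $|\chi|\le C_0/\sigma$, a solution
$\eta^{\out,\chi}$ on $\mathcal D^\out$, with $\eta_3^{\out,\chi}(s_c)=\chi$.
\end{itemize}
They depend continuously on $\sigma$ and $\chi$, they give real $z$ for real $s$,
and
\begin{equation}\label{bounds}
|\eta|\le\frac C{\sigma|\omega|^3};\qquad
|\eta_-|+|\eta_3|\le\frac C{\sigma|\omega|^2}\quad\text{if }\Im s\ge0 .
\end{equation}
The function $\mathcal G(\chi):=\eta_+^{\out,\chi}(s_c)$ has Lipschitz constant
at most $C/\sigma$.
\end{prop}

\begin{proof}
For small $\rho>0$ we cut off the corner at $i\pi$ by a segment through
$i\pi+\rho e^{-i\pi/3}$. The cut is vertical in $\mathcal D^\inn$ and has
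direction $e^{-i\pi/4}$ in $\mathcal D^\out$, where we also make the conjugate
cut. Let $\mathcal D_\rho$ denote either truncated domain. For each $j$ we join a
fixed base point $s_j$ to every point of $\mathcal D_\rho$ by a path in
$\mathcal D_\rho$ along which
\begin{equation}\label{desc}
\Re(\lambda_j\,ds)\ge C^{-1}|\lambda_j||ds| .
\end{equation}
Each leg listed below is followed only as far as needed. In $\mathcal D^\inn$ all
base points equal $10$, and the paths are as follows.
\begin{itemize}
\item For $j=+$: along $[10,s_2]$, then along $[s_2,i\pi]$, then vertically down.
\item For $j=-$: left along the real axis, then in the direction $e^{2\pi i/3}$.
\item For $j=3$: along $[10,s_2]$, then horizontally left.
\end{itemize}
In $\mathcal D^\out$ they are as follows.
\begin{itemize}
\item For $j=+$: from $-\infty+i\pi$ along the upper side and the cut, then in
the direction $e^{-i\pi/3}$, and vertically down below the real axis.
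\item For $j=-$: the conjugates of the paths for $j=+$.
\item For $j=3$: from $s_c$ along $\Sigma$ and the cut, or along their
conjugates, then horizontally left.
\end{itemize}
On each leg $\Re(\lambda_j\,ds)>0$ by Lemma~\ref{lem:roots} and \eqref{fold};
here we use that $|W|>2$ on $[10,s_2]$, where $\Re s>4$. The constant in
\eqref{desc} is independent of $\rho$. Indeed, as $s\to i\pi$, the argument of
$\lambda_+$ approaches $[0,\frac\pi3]$ in $\mathcal D^\out$ and
$[\frac\pi3,\frac{\pi+\epsilon}2]$ in $\mathcal D^\inn$. As $W\to0$ with
$\Im s\ge0$, the arguments of $\lambda_+,\lambda_-,\lambda_3$ approach
$[0,\frac\pi3]$, $[-\frac{2\pi}3,-\frac\pi3]$ and $[\frac{2\pi}3,\pi]$.

On bounded holomorphic functions in $\mathcal D_\rho$ we solve
\begin{equation}\label{inteq}
\eta_j(s)=g_j(s)+\int_{s_j}^se^{-\sigma\int_u^s\lambda_j}
\Bigl(\frac{\sigma\lambda_j\eta_jz_1}{1+z_1}+\frac{f_j}{\omega^2}\Bigr)(u)\,du .
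\end{equation}
Here $g_3=\chi\exp(-\sigma\int_{s_c}^s\lambda_3)$ in the outer case, and $g_j=0$
in all other cases. By \eqref{desc}, the integral is bounded by
\[
C\sup\bigl(|\eta||\eta_j|+\sigma^{-1}|\lambda_j|^{-1}|\omega|^{-2}\bigr),
\]
the supremum being taken along the path. We have
$|\lambda_j|\ge|\omega|/C$ and $|\omega|\ge\rho^{1/2}/C$. So, on a small ball,
the right-hand side of \eqref{inteq} has norm at most
$C(\|\eta\|^2+\sigma^{-1}\rho^{-3/2})$ and Lipschitz constant at most
$C(\|\eta\|+\sigma^{-1}\rho^{-3/2})$. If $\sigma\rho^{3/2}$ is large, it is a
contraction of a ball of fixed radius, and its fixed point has norm at most
$C\sigma^{-1}\rho^{-3/2}$.

By uniqueness the solutions for different $\rho$ agree, which proves the first
bound in \eqref{bounds}. Uniqueness also gives the reality statement. For
$j=-,3$ and $\Im s\ge0$ we have $|\lambda_j|\ge1/C$. Restarting \eqref{inteq}
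from the real axis, where $\eta=O(1/\sigma)$, gives the second bound. Finally,
for fixed $\rho$ the integral term has Lipschitz constant $O(1/\sigma)$ on
functions of size $O(1/\sigma)$. Since $g_+=0$, the assertion on $\mathcal G$
follows.
\end{proof}

\subsection{The exponentially small splitting}
Choose $C_0$ so that $|\eta_3^\inn(s_c)|\le C_0/(2\sigma)$, and define
\[
Z(\sigma):=\eta_+^\inn(s_c)-\mathcal G\bigl(\eta_3^\inn(s_c)\bigr),\qquad
\Phi(s):=-\int_{i\pi}^s\lambda_+\,ds .
\]

\begin{prop}\label{prop:split}
For large $\sigma$ we have $Z(\sigma)\ne0$, and a continuous branch of the
logarithm satisfies
\[
\log Z(\sigma)=\sigma\Phi(s_c)+O(\log\sigma).
\]
\end{prop}

\begin{proof}
Let $\eta^\out$ be the outer solution with $\chi=\eta^\inn_3(s_c)$.

\medskip\noindent\textbf{First step: the limit at the fold.}
Put $X=(\sigma/N)^{1/3}\omega$ and $Y=1+\eta_+$. By
\eqref{fold}--\eqref{bounds}, along subsequences $\sigma\to\infty$ the functions
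$Y^\out$ and $Y^\inn$ converge locally uniformly to solutions of
\[
Y_X=X^2\,\frac{Y-1}Y+\frac YX,\qquad Y=1+O(|X|^{-3}).
\]
The limits are defined for $|X|>K$, in the sectors $0\le\arg X\le\frac\pi3$ and
$\frac\pi3\le\arg X\le\frac{\pi+\epsilon}2$ respectively. Set
$\theta=X^2/2-Y/X$. Then $\theta_X=X/Y$, and so $dX/d\theta=X^2/2-\theta$.
Consequently
\[
\psi:=\exp\Bigl(-\frac12\int X\,d\theta\Bigr)
=\exp\Bigl(-\frac{X^3}6+O(\log|X|)\Bigr)
\]
solves the Airy equation $\psi_{\theta\theta}=\theta\psi/2$.

For the outer limit, $\psi\to0$ along $\arg X=0$, where $\arg\theta\to0$. Thus
$\psi$ is a multiple of $\operatorname{Ai}(2^{-1/3}\theta)$. For the inner limit,
$\psi\to0$ along $\arg X=\frac{\pi+\epsilon}2$, where
$\arg\theta\to\pi+\epsilon$. Thus $\psi$ is a multiple of
$\operatorname{Ai}(2^{-1/3}e^{2\pi i/3}\theta)$. On these rays the relations
$X=-2\psi_\theta/\psi$ and $\theta\sim X^2/2$ determine $\theta(X)$ for large
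$|X|$. So the limits do not depend on the subsequence.

The two Airy functions are linearly independent. By uniqueness for the equation
of $Y$, the two limits therefore differ at every point of the common ray
$\arg X=\frac\pi3$. Let $s^\sigma\in\Sigma$ be the point with $|X|=K_1$, where
$K_1>K$ is large and fixed, and let $v=\eta^\inn-\eta^\out$. We have shown that
\begin{equation}\label{top}
v_+(s^\sigma)\ \text{converges to a nonzero number as }\sigma\to\infty .
\end{equation}

\medskip\noindent\textbf{Second step: propagation along $\Sigma$.}
By \eqref{eta} and \eqref{bounds},
\[
\partial_sv_j=-\sigma\lambda_jv_j
+O\bigl((|\lambda_j||\omega|^{-3}+|\omega|^{-2})|v|\bigr).
\]
Between $s_c$ and $s^\sigma$ the error is at most $C\sigma K_1^{-3}|v|$. When we
move upward along $\Sigma$, the growth rate of $v_j$ is
$\sigma\Re(\lambda_je^{-i\pi/3})$. By Lemma~\ref{lem:roots}(b), the rate for
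$j=+$ exceeds the other two by at least $\sigma/C$. Hence the cone
$\max\{|v_-|,|v_3|\}\le|v_+|$ is invariant if $K_1$ is large. The vector
$v(s_c)=(Z,\bar Z,0)$ lies in this cone, and it is nonzero by \eqref{top}. Since
$|\lambda_+|\le C|\omega|$ on $\Sigma$, we conclude that
\[
\partial_s\log v_+=-\sigma\lambda_++O(|s-i\pi|^{-1}).
\]
We integrate from $s^\sigma$ to $s_c$, and use \eqref{top} together with
$\sigma\Phi(s^\sigma)=O(1)$.
\end{proof}

\subsection{Matching}
We now prove Theorem~\ref{thm:prof}. By Lemma~\ref{lem:phase}, there is a real
point $s_*=s(W_*)$ with $DU^2<W_*<3$ and $\Phi(s_*)=-i\Theta_d$. The function
$\Re\Phi$ is strictly increasing on $[s_c,10]$, since $\Re\lambda_+<0$ there.

Let $s_\infty(\kappa)=s(W_\infty(\kappa))$. By Proposition~\ref{prop:front}, we
can choose an interval $I=[\kappa_1,\kappa_2]$ with
\begin{equation}\label{I}
s_\infty(\kappa_1)<s_*<s_\infty(\kappa_2),
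\end{equation}
on which $s_\infty$ is so close to $s_*$ that $4<s_\infty<6$ and
$|\Phi(s_\infty)+i\Theta_d|<\Theta_d/4$.

\medskip\noindent\textbf{First step: the front orbits at $s=s_c$.}
Let $w^\inn(s)$ be the real solution given by $\eta^\inn$ on $[s_c,10]$. By
\eqref{zsys} and \eqref{bounds}, both $w^\inn$ and $w^\inn_s$ are $O(1/\sigma)$.
For a front orbit with $\kappa\in I$ and $\delta=1/(2\sigma)$, write
$w-w^\inn(s)=\mathsf E\,(\zeta,\bar\zeta,\chi)$. As long as $|\chi|\le|\zeta|$
and $\zeta$ is small, \eqref{wsys} gives
\begin{equation}\label{pass}
\begin{gathered}
(\log\zeta)'=\lambda_++O(\sigma^{-1}+|\zeta|),\qquad
\chi'=\lambda_3\chi+O\bigl((\sigma^{-1}+|\zeta|)|\zeta|\bigr),\\
s'=-\sigma^{-1}+O(\sigma^{-2}+|\zeta|).
\end{gathered}
\end{equation}
Since $\lambda_3<\Re\lambda_+<0$, the region $|\chi|\le|\zeta|\le\zeta_0$ is
forward invariant for a small $\zeta_0>0$, as long as $s\in[s_c,10]$. In this
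region $\zeta$ decays exponentially. By \eqref{spiral}, the compactness of $I$
and continuous dependence on $\delta$, all our orbits lie in the region, with
$\zeta\ne0$, at a time independent of $\kappa$ and of large $\sigma$.

After a further time $C\log\sigma$ we have, uniformly in $\kappa\in I$,
\[
|\zeta|\le\sigma^{-2},\qquad\log\zeta=O(\log\sigma),\qquad
s=s_\infty(\kappa)+o(1).
\]
The last relation follows by comparison with $\delta=0$ on an arbitrarily long
fixed interval, and from \eqref{pass} afterwards. From this time on, \eqref{pass}
gives $(\log\zeta-\sigma\Phi(s))'=O(1/\sigma)$, and the orbit reaches $s=s_c$
transversally after a time $O(\sigma)$. At that point
\begin{equation}\label{arrive}
\log\zeta=\sigma\bigl(\Phi(s_c)-\Phi(s_\infty(\kappa))\bigr)+o(\sigma),
\end{equation}
for a branch of the logarithm that is continuous in $(\kappa,\sigma)$.

\medskip\noindent\textbf{Second step: choice of the parameters.}
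At $s=s_c$ the front orbit has coordinates
$\eta=\eta^\inn-4\sigma\omega\,(\zeta,\bar\zeta,\chi)$, and
$|\eta_3|\le C_0/\sigma$. By the Lipschitz bound for $\mathcal G$,
\[
\eta_+-\mathcal G(\eta_3)=Z-4\sigma\omega\zeta\bigl(1+O(1/\sigma)\bigr)
=Z\bigl(1-e^{\mathcal F(\kappa,\sigma)}\bigr).
\]
Proposition~\ref{prop:split} and \eqref{arrive} allow us to take $\mathcal F$
continuous, with
\begin{equation}\label{F}
\mathcal F(\kappa,\sigma)=-\sigma\Phi(s_\infty(\kappa))+o(\sigma)
\qquad\text{uniformly on }I .
\end{equation}
Let $k$ be large, and consider $\mathcal F-2\pi ik$ on the rectangle
$I\times[\pi k/\Theta_d,4\pi k/\Theta_d]$. By \eqref{I}, its real part is
positive for $\kappa=\kappa_1$ and negative for $\kappa=\kappa_2$. Its imaginary
part is negative on the lower side and positive on the upper side. The
Poincar\'e--Miranda theorem gives a zero $(\kappa^{(k)},\sigma_k)$. The real part
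of \eqref{F} shows that $s_\infty(\kappa^{(k)})\to s_*$. The imaginary part then
gives $\sigma_k\Theta_d=2\pi k+o(k)$.

\medskip\noindent\textbf{Third step: behaviour at infinity.}
For these parameters $\eta_+=\mathcal G(\eta_3)$ at $s_c$. The front orbit
therefore coincides with an outer solution for all $s\le s_c$. In particular it
is global and $H>0$. Along this solution
\[
s'=-\frac{1+z_1}\sigma,\qquad\frac{yH_y}H=2-\delta\,\frac{1+z_1}\omega,
\]
where $z_1$ is small and holomorphic in a half-strip. By Cauchy's estimates, all
$\xi$-derivatives of $yH_y/H$ are bounded. Hence $|y^j\partial_y^jH|\le C_jH$ for
large $y$. Equation \eqref{prof4} now gives $\gamma-yH_y/H=O(W)$, and $W$ decays
exponentially in $\xi$. So $\log(y^{-\gamma}H)$ has a finite limit, and
\eqref{far} holds. This proves Theorem~\ref{thm:prof}.\qed

\subsection{Return to the free boundary problem}
Let $h$ be given by \eqref{ans}, with a profile from Theorem~\ref{thm:prof}.
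Since $\dot R=-\sigma R^{1-2\delta}$, equation \eqref{prof4} is \eqref{tfe}. By
\eqref{prof} and \eqref{front}, $H(\Delta H)_y\to-1$ as $y\searrow1$. The radial
component of $h\nabla\Delta h$ thus tends to $-\sigma R^{2\gamma-3}=\dot R$ at
the contact line, and \eqref{fb} holds. The flux $h^2\nabla\Delta h$ tends to
zero there, so the equation holds in the sense of distributions. From
\eqref{front} and \eqref{far} we get
\[
|\nabla h|=O(|x|^{\gamma-1}),\qquad|h\nabla\Delta h|=O(|x|^{2\gamma-3}),
\]
uniformly in $t$, and both exponents are positive. Finally, \eqref{far} gives
$h\to\sigma^{1/2}H_\infty|x|^\gamma$ with all derivatives, away from the origin.
This proves Theorem~\ref{thm:plane}.

For $d=1$ we keep only the component $x>R(t)$ of the wet set. Since
$\sigma^{1/2}R^{\gamma-3/2}=|\dot R|^{1/2}$, Theorem~\ref{thm:line} follows from
\eqref{front} and \eqref{far}.\qed

\appendix
\section{Appendix}
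Let $\Im W\ge0$, with $W\ne0$ and $W\notin(-\infty,-13]\cup[15,\infty)$. There is
a unique $\vartheta=\alpha+i\varphi$, with $\alpha>0$ and
$0\le\varphi\le\frac\pi3$, such that
\[
\cosh3\vartheta=-9\sqrt3/W\quad(d=1),\qquad\cosh3\vartheta=-1-27/W\quad(d=2).
\]
Put $(\beta,\nu)=(2/\sqrt3,\sqrt3)$ if $d=1$ and $(\beta,\nu)=(4/3,2)$ if $d=2$.
The roots of \eqref{char} are
\[
\lambda_+=\beta(\cosh\vartheta-\nu),\qquad
\lambda_-=\beta\bigl(\cosh(\vartheta-\tfrac{2\pi i}3)-\nu\bigr),\qquad
\lambda_3=\beta\bigl(\cosh(\vartheta+\tfrac{2\pi i}3)-\nu\bigr).
\]

\begin{lem}\label{lem:roots}
For these $W$ the following statements hold.
\begin{itemize}
\item[(a)] $\arg\lambda_3\in(\frac{2\pi}3,\pi]$ and
$\arg\lambda_-\in(-\pi,-\frac\pi3)$. Moreover, $\Im\lambda_+>0$ unless $W<0$, and
$\lambda_+>0$ if $-1<W<0$.
\item[(b)] $\Re\bigl((\lambda_+-\lambda_j)e^{-i\pi/3}\bigr)>0$ for $j=-,3$.
\item[(c)] $\arg\lambda_+<\frac{5\pi}6$ if $|W|\le1$ and $W\ne-1$;
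$\arg\lambda_+>\frac\pi2$ if $|W|>1$; and $\arg\lambda_+>\frac{2\pi}3$ if
$|W|\ge2$.
\item[(d)] $|W|\le1$ on $\mathcal D^\out$, and $|W|>1$ if $\Im s>\pi$.
\item[(e)] On $\Sigma$ we have $|W|>0.628$ and $\arg\lambda_3>\frac{5\pi}6$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is read off from the formulas for the roots. For (b), note that
$\lambda_+-\lambda_3$ and $\lambda_+-\lambda_-$ are positive multiples of
$-i\sinh(\vartheta+\frac{i\pi}3)$ and $i\sinh(\vartheta-\frac{i\pi}3)$. Their
arguments lie in $(-\frac\pi6,\frac\pi6)$ and $(0,\frac\pi2]$ respectively.

For (c), let $j$ range over $2,d,d+2$. We always have
$\arg(\lambda_++\beta\nu)\in[0,\frac\pi3]$. If also
$\arg\lambda_+\ge\frac{5\pi}6$, then $\lambda_+$ lies in a right triangle with
hypotenuse $[-\beta\nu,0]$, hence in the disc with that diameter. As
$\beta\nu\le2d$, we get $|\lambda_++j|\le j$, strictly for $j=d+2$. So $|W|>1$ by
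\eqref{char}. If $\arg\lambda_+\le\frac\pi2$, then $|\lambda_++j|\ge j$ and
$|W|\le1$. If $\arg\lambda_+\le\frac{2\pi}3$, then
$|\lambda_++j|\ge\sqrt3\,j/2$ and $|W|<2$.

For (d) and (e), write $W=\rho e^{i\psi}$ with $0\le\psi\le\pi$. Then
\[
\sqrt3\,\Re s+\Im s=g(\rho,\psi):=\sqrt3(1+\log\rho)+\psi
+2\rho\cos(\psi-\tfrac\pi6).
\]
The upper half of the unit disc is mapped onto the part of the strip
$0\le\Im s\le\pi$ to the left of the arc $1+e^{i\psi}+i\psi$. The function
$g(1,\cdot)$ first increases from $2\sqrt3$ and then decreases to $\pi$. So the
arc lies to the right of $\Sigma$, which proves (d).

For $\rho\le0.628$ the function $g$ increases with $\rho$. The local maxima of
$g(0.628,\cdot)$ are at $\psi=\frac\pi6+\arcsin(1/1.256)$ and $\psi=\pi$, with
values $3.130\ldots$ and $2.98\ldots$. Both are less than $\pi$, so $|W|>0.628$
on $\Sigma$. If $\arg\lambda_3\le\frac{5\pi}6$, then
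$3\sinh\alpha-\cosh\alpha\ge2\nu$, that is, $e^\alpha\ge\nu+\sqrt{\nu^2+2}$. It
follows that $|\cosh3\vartheta|\ge\sinh3\alpha$ exceeds $31$ if $d=1$ and $44$ if
$d=2$. In both cases $|W|<0.628$, and (e) follows.
\end{proof}

\begin{lem}\label{lem:phase}
There is a unique $W_*\in(DU^2,3)$ with $\Re\Phi(s(W_*))=0$. The number
$\Theta_d:=-\Im\Phi(s(W_*))$ satisfies $6.1<\Theta_1<6.2$ and
$9.1<\Theta_2<9.3$.
\end{lem}

\begin{proof}
Let $\mu=\lambda_++2$, so that $d\Phi=(2-\mu)(dW+dW/W)$ and $\mu=2$ at the fold.
By \eqref{char}, $\Phi=\phi(\mu)-\phi(2)$, where, with principal logarithms,
\begin{align*}
\phi&=(2-\mu)W+3\mu+4\log\mu-4\log(\mu-1)-6\log(\mu+1)&&(d=1),\\
\phi&=(2-\mu)W+3\mu+8/\mu-8\log(\mu+2)&&(d=2).
\end{align*}
For $0<W<15$, put $u=\Re\mu$. If $d=1$, then $(\Im\mu)^2=3u^2-1$ and
\[
W=\frac3{u(4u^2-1)},\qquad\Re\phi=(2-u)W+3u-5\log2u-\log(2u+1).
\]
If $d=2$, then $(\Im\mu)^2=3u^2+4u$ and
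\[
W=\frac2{u(1+u)^2},\qquad\Re\phi=(2-u)W+3u+\frac2{1+u}-8\log(2+2u).
\]
These formulas give the following rounded values.
\[
\begin{array}{c|c|c|c|c}
d&u&W&\Re\Phi&-\Im\Phi\\\hline
1&0.792&2.510&-0.022&6.11\\
1&0.790&2.538&\phantom-0.025&6.15\\
2&0.382&2.741&-0.015&9.20\\
2&0.380&2.764&\phantom-0.035&9.25
\end{array}
\]
Both $\Re\Phi$ and $-\Im\Phi$ increase strictly with $W\in(1/9,15)$, because
$\Re\lambda_+<0<\Im\lambda_+$. Since $DU^2=2.34375$ for $d=1$ and $DU^2=2.7225$
for $d=2$, the lemma follows.
\end{proof}

\end{document}
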